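\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Heis}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\JJ}{\mathcal J}
\newcommand{\ha}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[The Cauchy integral in Carnot groups]{The Cauchy integral and Menger curvature\\ in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit in every Carnot group an odd, $-1$-homogeneous kernel whose symmetrization over any three points is comparable to the square of their Menger curvature. With this substitute for Melnikov's identity we describe all nonatomic Radon measures, doubling or not, on which the odd $1$-dimensional singular integrals are $L^2$ bounded. Boundedness of this one operator is equivalent to boundedness of all of them, to a curvature condition, and to a Carleson condition on $\beta$-numbers. These conditions are preserved by bi-Lipschitz maps, even between different groups. For a $1$-regular set they hold exactly when the set lies in a regular curve. Our proofs use no corona decomposition, and in the plane they give short proofs of theorems of Tolsa and of Azzam and Tolsa.
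\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a metric space. The \emph{Menger curvature} $c(x,y,z)$ of three distinct points is the reciprocal of the circumradius of a planar triangle with the same side lengths. It is zero if that triangle is degenerate or if two of the points coincide. The \emph{curvature} of a measure $\mu$ is
\[
c^2(\mu)=\iiint c(x,y,z)^2\,d\mu(x)\,d\mu(y)\,d\mu(z).
\]
We say that $\mu$ has \emph{linear growth} if $\mu(B(x,t))\le Ct$ for all balls.

In the plane, Melnikov \cite{Me} discovered the identity
\begin{equation}\label{melnikov}
\sum_{\pi\in S_3}\frac1{(z_{\pi(2)}-z_{\pi(1)})\overline{(z_{\pi(3)}-z_{\pi(1)})}}=c(z_1,z_2,z_3)^2 .
\end{equation}
It converts the $L^2$ norm of the Cauchy integral, which depends on cancellation, into a positive geometric quantity \cite{MV}. Combined with the ideas of Jones' Traveling Salesman Theorem \cite{J}, it led to a complete description of the measures on which $1$-dimensional singular integrals are bounded.

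\begin{theorem}[\cite{MV,NTV,T1,T2,T3,AT}]\label{euclid}
For a nonatomic Radon measure $\mu$ in the plane, the following are equivalent.
\begin{enumerate}
\item The Cauchy integral is bounded on $L^2(\mu)$.
\item Every smooth, odd, $1$-dimensional singular integral is bounded on $L^2(\mu)$.
\item $\mu$ has linear growth and $c^2(\mu|_B)\le C\mu(B)$ for all balls $B$.
\item $\mu$ has linear growth and its squared $L^2$ $\beta$-numbers, weighted by density, satisfy a Carleson condition.
\end{enumerate}
These properties are preserved by bi-Lipschitz maps of the plane.
\end{theorem}

For arclength on a $1$-regular set, these conditions mean that the set lies in a regular curve, by theorems of David \cite{D} and of Mattila, Melnikov and Verdera \cite{MMV}. General measures, which are the ones relevant to analytic capacity, are much harder to treat. The proofs in \cite{T2,T3,AT} rest on delicate corona decompositions.

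Far less is known in nonabelian Carnot groups. Chousionis, Li and Zimmerman \cite{CLZ} proved one direction of the Traveling Salesman Theorem in every such group by means of a curvature inequality for the Hebisch--Sikora norm. They deduced, as in \cite{CL}, that certain nonnegative kernels are bounded on regular curves. Li \cite{Li} obtained both directions using stratified $\beta$-numbers. In the first Heisenberg group $\Heis$, F\"assler and Orponen \cite{FO} extended David's theorem to odd and horizontally odd kernels, and Chousionis, Li and Zhang \cite{CLZh} showed that a single nonnegative kernel detects the $1$-regular subsets of regular curves. In arbitrary Carnot groups, general kernels were treated on $C^{1,\alpha}$ curves in \cite{CLZ2}. All of these results on singular integrals concern Ahlfors regular sets, and we know of no earlier counterpart of \eqref{melnikov} in a nonabelian group.

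We will show that \eqref{melnikov} and all of Theorem \ref{euclid} have counterparts in every Carnot group $\G$. Let $r$ be the step of $\G$. We write points in exponential coordinates as $p=p_1+\dots+p_r$, with $p_i$ in the $i$th layer $V_i$. We denote the dilations by $\delta_t$, the Hebisch--Sikora norm of Section \ref{prelim} by $\|\cdot\|$, and we put $d(x,y)=\|x^{-1}y\|$. For a small constant $\omega>0$, define the \emph{Cauchy kernel} of $\G$ to be the vector-valued function
\[
\CC(p)=\left(\frac{p_1}{\|p\|^2},\ \omega\frac{p_2}{\|p\|^3},\ \dots,\ \omega^{r-1}\frac{p_r}{\|p\|^{r+1}}\right).
\]
In the plane this is $1/\bar z$. In $\Heis$, a kernel of this form with the Kor\'anyi norm was studied by Chousionis and Mattila \cite{CM}.

\begin{theorem}\label{perm}
Let $\G$ be a Carnot group, and fix $\omega>0$ sufficiently small. There is $C\ge1$ such that, for all distinct $x_1,x_2,x_3\in\G$,
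\[
\frac1C\,c(x_1,x_2,x_3)^2\le\sum_{\pi\in S_3}\ip{\CC(x_{\pi(1)}^{-1}x_{\pi(2)})}{\CC(x_{\pi(1)}^{-1}x_{\pi(3)})}\le C\,c(x_1,x_2,x_3)^2 .
\]
\end{theorem}

Call $K\in C^\infty(\G\setminus\{0\})$ an \emph{odd kernel} if $K(p^{-1})=-K(p)$ and the functions $tK\circ\delta_t$, $t>0$, are bounded in $C^n(\{1/2\le\|p\|\le2\})$ for every $n$. These are the usual $1$-dimensional Calder\'on--Zygmund bounds, and homogeneity is not required. Put
\[
T^K_\ve\mu(x)=\int_{d(x,y)>\ve}K(y^{-1}x)\,d\mu(y).
\]
We say that $K$ is \emph{bounded on $L^2(\mu)$} if $\|T^K_\ve(f\mu)\|_{L^2(\mu)}\le C\|f\|_{L^2(\mu)}$ for all $\ve>0$ and all compactly supported $f\in L^2(\mu)$. Flatness will be measured by
\[
\beta_\mu(x,t)^2=\inf_{e\in V_1,\,|e|=1}\ \frac1t\int_{B(x,t)}\dist\big(\delta_{1/t}(x^{-1}y),\R e\big)^2\,d\mu(y),
\]
where $\dist$ is Euclidean distance. This is a centered $L^2$ version of the stratified numbers of \cite{Li}. Our main result is the following.

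\begin{theorem}\label{main}
Let $\mu$ be a nonatomic Radon measure on a Carnot group $\G$. The following are equivalent.
\begin{enumerate}
\item The Cauchy kernel $\CC$ is bounded on $L^2(\mu)$.
\item Every odd kernel is bounded on $L^2(\mu)$.
\item $\mu$ has linear growth and $c^2(\mu|_B)\le C\mu(B)$ for all balls $B$.
\item $\mu$ has linear growth and, for all $R>0$ and all balls $B$ of radius $R$,
\[
\int_B\int_0^R\beta_\mu(x,t)^2\,\frac{\mu(B(x,t))}t\,\frac{dt}t\,d\mu(x)\le C\mu(2B).
\]
\end{enumerate}
\end{theorem}

Although the kernels and the $\beta$-numbers refer to the group law, these conditions depend only on the bi-Lipschitz class of the measure.

\begin{theorem}\label{bilip}
Suppose that $\mu$ satisfies the conditions of Theorem \ref{main}, and let $f$ be a bi-Lipschitz map from the support of $\mu$ into a Carnot group $\G'$. Then $f_\#\mu$ satisfies these conditions in $\G'$.
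\end{theorem}

A closed set $E$ is \emph{$1$-regular} if $\ha^1(E\cap B(x,t))$ is comparable to $t$ for $x\in E$ and $0<t<\diam E$. By a \emph{regular curve} we mean a connected $1$-regular set. Combining our results with known theorems on curvature in metric spaces, we obtain versions of the theorems of David, of Mattila, Melnikov and Verdera, and of David and L\'eger \cite{Le} in every Carnot group.

\begin{theorem}\label{sets}
Let $\G$ be a Carnot group.
\begin{enumerate}
\item A $1$-regular set $E\subset\G$ lies in a regular curve if and only if $\CC$ is bounded on $L^2(\ha^1|_E)$. In that case every odd kernel is bounded on $L^2(\ha^1|_E)$.
\item A Borel set $E\subset\G$ with $\ha^1(E)<\infty$ is rectifiable if and only if $\ha^1$-almost all of it is covered by countably many compact sets $F\subset E$ such that $\CC$ is bounded on $L^2(\ha^1|_F)$.
\end{enumerate}
\end{theorem}

Our starting point is a two-sided form of the curvature inequality of \cite{CLZ}. After that, the main estimates come from the symmetrization method of \cite{Me,MV}. This method has been applied to other kernels with positive symmetrization \cite{P,CMPT}, and to kernels whose symmetrization changes sign \cite{CMT}. We apply it to positive definite forms whose symmetrization is \emph{zero} or \emph{negative} on collinear triples. A form of the first kind bounds the oscillation of the density of $\mu$, and a form of the second kind gives bi-Lipschitz invariance. They take the place of the corona decompositions.

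Section \ref{prelim} fixes the norm and the notation. Theorem \ref{perm} is proved in Section \ref{curvature} and Theorem \ref{main} in Section \ref{measures}. Section \ref{maps} treats bi-Lipschitz maps, and Section \ref{regular} contains the proof of Theorem \ref{sets}.

\section{Preliminaries on Carnot groups}\label{prelim}

A \emph{Carnot group} of step $r$ is a connected, simply connected Lie group $\G$ whose Lie algebra splits as $V_1\oplus\dots\oplus V_r$, with $[V_1,V_i]=V_{i+1}$ and $V_{r+1}=\{0\}$. We identify $\G$ with its Lie algebra through the exponential map. Then $p^{-1}=-p$, and the dilations $\delta_tp=\sum_it^ip_i$ are automorphisms. We write
\[
p'=p_2+\dots+p_r,\qquad p_{<i}=p_1+\dots+p_{i-1}.
\]

Choose a Euclidean norm $|\cdot|$ for which the layers are orthogonal. Given $\eta\in(0,1)$, we can multiply this norm by a large constant so that $|[p,q]|\le\eta|p||q|$. By the Baker--Campbell--Hausdorff formula,
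\[
pq=p+q+R(p,q),
\]
where $R$ is a finite linear combination of nested brackets ending in $[p,q]$. Thus $R_1=0$, the component $R_i$ depends only on $p_{<i}$ and $q_{<i}$, and $|R(p,q)|\le C_r|[p,q]|$ when $|p|,|q|\le1$. We fix $\eta$ with $C_r\eta\le1/20$. Then
\begin{equation}\label{R}
|R(p,q)|\le\tfrac1{20}|p||q|,\qquad |R_i(p,q)|\le|p_{<i}||q_{<i}|\qquad(|p|,|q|\le1).
\end{equation}

Let $\Sp$ be the Euclidean unit sphere. For $p\ne0$, the \emph{Hebisch--Sikora norm} \cite{HS} is the unique number $\|p\|>0$ such that
\[
\hat p:=\delta_{1/\|p\|}p\in\Sp,
\]
and $\|0\|=0$. This norm is homogeneous, even, and smooth away from $0$. Since $p=\delta_{\|p\|}\hat p$,
\begin{equation}\label{norms}
\|p\|^r\le|p|\le\|p\|\le 1\qquad\text{whenever }|p|\le1 .
\end{equation}
The function $d(x,y)=\|x^{-1}y\|$ is a metric, by \cite{HS} or by Lemma \ref{excess} below. It is bi-Lipschitz equivalent to the Carnot--Carath\'eodory metric, so $(\G,d)$ is complete, doubling and quasiconvex. Balls are closed.

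We compare two directions $a,b\in\Sp$ by means of
\begin{align*}
D(a,b)&=\big(|a_1-b_1|^2+|a'|^2+|b'|^2\big)^{1/2},\\
\Lambda(a,b)&=\min\{|a-b|,|a+b|\}+|a'|+|b'| .
\end{align*}
We have $D\le2$, and $D(a,b)=0$ exactly when $a=b\in V_1$. The quantity $\Lambda$ ignores the signs of $a$ and $b$, and it satisfies the triangle inequality. For $0<s,t\le1$,
\[
[\delta_sa,\delta_tb]=st[a_1-b_1,b_1]+[\delta_sa',\delta_tb]+[sa_1,\delta_tb'],
\]
and therefore
\begin{equation}\label{RD}
|R(\delta_sa,\delta_tb)|\le\tfrac1{10}\,st\,D(a,b).
\end{equation}

If $\|p\|=1$ and $\|h\|\le1$, then \eqref{R} and \eqref{norms} show that $ph$ and $hp$ are within Euclidean distance $2\|h\|$ of $p$. By scaling and oddness, every odd kernel satisfies the standard estimates
\begin{equation}\label{CZ}
|K(y^{-1}x)|\le\frac A{d(x,y)},\qquad|K(y^{-1}x)-K(y^{-1}\tilde x)|\le A\frac{d(x,\tilde x)}{d(x,y)^2}
\end{equation}
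for $d(x,y)\ge A\,d(x,\tilde x)$, with $A=A(K)$, and likewise in the variable $y$.

The constants implicit in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $(\G,d)$ unless we say otherwise.

\section{Curvature and the Cauchy kernel}\label{curvature}

Any three distinct points can be labeled $x,y,z$ so that
\[
\ell:=d(x,y)\ \le\ m:=d(y,z)\ \le\ L:=d(x,z).
\]
We then call the triple \emph{ordered} and $y$ its \emph{middle point}. Throughout the paper, we attach to an ordered triple the notation
\[
a=\widehat{x^{-1}y},\qquad b=\widehat{y^{-1}z},\qquad w=\widehat{x^{-1}z},\qquad\kappa=D(a,b)^2 .
\]
In any metric space we have $L/2\le m\le L$, and Heron's formula gives
\begin{equation}\label{heron}
c(x,y,z)^2=\frac{(\ell+m+L)(\ell+m-L)(\ell+L-m)(m+L-\ell)}{(\ell mL)^2}\approx\frac{\ell+m-L}{\ell L^2}.
\end{equation}

\subsection{Preliminary lemmas}

The first lemma computes the defect in the triangle inequality. Its lower bound follows the approach of \cite{HS} and \cite[Lemma 3.4]{CLZ}; see also \cite{Li}. We need both bounds, uniformly in the ratio $\|p\|/\|q\|$.

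\begin{lemma}\label{excess}
For $p,q\ne0$,
\[
\|p\|+\|q\|-\|pq\|\approx\min\{\|p\|,\|q\|\}\,D(\hat p,\hat q)^2 .
\]
\end{lemma}

\begin{proof}
Put $s=\|p\|$, $t=\|q\|$, $a=\hat p$, $b=\hat q$ and $D=D(a,b)$. After a dilation, and after replacing $(p,q)$ by $(-q,-p)$ if necessary, we have $s+t=1$ and $s\le t$. Let $g=pq=\delta_sa+\delta_tb+R$. Since
\[
|g_1|^2=s|a_1|^2+t|b_1|^2-st|a_1-b_1|^2,
\]
we get
\begin{equation}\label{defect}
1-|g|^2=st|a_1-b_1|^2+s|a'|^2+t|b'|^2-|g'|^2 .
\end{equation}
We have $|g'|\le s^2|a'|+t^2|b'|+|R|$ and $s^2|a'|+t^2|b'|\le D$. By convexity and \eqref{RD},
\[
|g'|^2\le s^3|a'|^2+t^3|b'|^2+2D|R|+|R|^2\le s^3|a'|^2+t^3|b'|^2+\tfrac12stD^2 .
\]
As $s-s^3\ge st$ and $t-t^3\ge st$, this gives $1-|g|^2\ge\frac12stD^2$.

On the other hand, $g-b=s(a_1-b_1)+\delta_sa'+(\delta_tb'-b')+R$, so
\begin{equation}\label{gb}
|g-b|\lesssim sD .
\end{equation}
Hence $|b'|^2-|g'|^2\le2|b'||g-b|\lesssim sD^2$, and \eqref{defect} yields $1-|g|^2\lesssim sD^2$. Finally, $1-\|g\|\approx1-|g|^2$ by \eqref{norms}.
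\end{proof}

\begin{lemma}\label{triple}
Every ordered triple satisfies
\begin{gather}
\ell+m-L\approx\ell\kappa,\qquad c(x,y,z)^2\approx\kappa/L^2,\label{ck}\\
|a-b|\lesssim\sqrt\kappa,\qquad|w-b|\lesssim(\ell/L)\sqrt\kappa,\label{dirs}\\
\Lambda(a,b)^2\approx\kappa,\qquad\Lambda(a,w)^2+\Lambda(b,w)^2\lesssim\kappa .\label{angles}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that $L=1$, so that $w=\delta_\ell a\cdot\delta_mb$. Lemma \ref{excess} and \eqref{heron} give \eqref{ck}. The first bound in \eqref{dirs} is clear. For the second, let $g=\delta_{1/(\ell+m)}w$. Then $|g-b|\lesssim\ell\sqrt\kappa$ by \eqref{gb}, and $|w-g|\lesssim\ell+m-1\lesssim\ell\kappa$. The upper bounds in \eqref{angles} follow from \eqref{dirs}.

It remains to prove that $\sqrt\kappa\lesssim\Lambda(a,b)$. This is clear if $\Lambda(a,b)\ge1/4$ or if $|a-b|\le|a+b|$. Otherwise $|a+b|$, $|a'|$ and $|b'|$ are all at most $1/4$, so $\ip{a_1}{b_1}\le-3/4$. Using $\ell\le m$ and \eqref{R}, we obtain
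\[
|w_1|^2\le m^2|b_1|^2-\tfrac12\ell m,\qquad|w'|^2\le\big(m|b'|+\tfrac3{10}\ell\big)^2\le m^2|b'|^2+\tfrac14\ell m .
\]
Then $|w|<m\le1$, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{perm}}

The sum in the theorem is symmetric and homogeneous of degree $-2$, so we may take an ordered triple with $L=1$. The $i$th component of $\CC(p)$ is $\omega^{i-1}\hat p_i/\|p\|$. Since $\CC$ is odd, the sum equals
\[
\frac2{\ell m}\sum_{i=1}^r\omega^{2i-2}Q_i,\qquad Q_i=\ip{ma_i+\ell b_i}{w_i}-\ip{a_i}{b_i}.
\]
By \eqref{ck}, we must show that $\sum_i\omega^{2i-2}Q_i$ is comparable to $\ell\kappa$. We have $w_i=\ell^ia_i+m^ib_i+R_i$, where $R=R(\delta_\ell a,\delta_mb)$. Therefore
\begin{equation}\label{Q}
Q_i=m\ell^i|a_i|^2+\ell m^i|b_i|^2-\theta_i\ip{a_i}{b_i}+\ip{ma_i+\ell b_i}{R_i},
\end{equation}
where $\theta_i=1-\ell^{i+1}-m^{i+1}$. Set
\[
Z_i^2=\ell^{i-1}|a_i|^2+|b_i|^2,\qquad W_i^2=\sum_{j<i}Z_j^2 .
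\]

\emph{The first layer.} Let $\gamma=(\ell+m)^2-1$. Then $\gamma\approx\ell\kappa$ by \eqref{ck}, and $\gamma\le\ell^2+2\ell m\le3\ell m$. Formula \eqref{Q} becomes
\[
Q_1=\Big(\ell m-\frac\gamma4\Big)|a_1-b_1|^2+\frac\gamma4|a_1+b_1|^2 .
\]
Both coefficients are at least $\gamma/12$, so
\begin{equation}\label{Q1}
\ell\kappa Z_1^2\lesssim Q_1\lesssim\ell\kappa .
\end{equation}

\emph{The higher layers.} Let $i\ge2$. Since $1-m\le\ell$, we have $|\theta_i|\lesssim\ell$. Also $|a_i|,|b_i|\le\sqrt\kappa$, and $|R|\le\ell\sqrt\kappa$ by \eqref{RD}. Thus
\begin{equation}\label{Qup}
|Q_i|\lesssim\ell\kappa .
\end{equation}
This proves the upper bound in the theorem. We claim that any negativity of $Q_i$ is controlled by the lower layers:
\begin{equation}\label{Qlow}
Q_i\ge\ell\,(c_0Z_i^2-C_0W_i^2),
\end{equation}
where $c_0,C_0>0$ depend only on $\G$.

Splitting at the $i$th layer gives
\[
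|(\delta_\ell a)_{<i}|\le\ell W_i,\qquad|\delta_\ell a|\le\ell^i+\ell W_i,\qquad|\delta_mb|\le m^i+r\ell W_i .
\]
In the last bound we used $0\le m^j-m^i\le r\ell$ for $j<i$. By \eqref{R}, it follows that $|R_i|\le\ell W_i^2$ and
\begin{equation}\label{one}
1=|w|\le m^i+\tfrac{21}{20}\ell^i+C\ell W_i .
\end{equation}
If $m<3/5$, then $m^i+\frac{21}{20}\ell^i<3/4$. Hence $W_i\gtrsim1$, and \eqref{Qlow} follows from \eqref{Qup}.

Suppose that $m\ge3/5$. Since $1-m^{i+1}\le\frac32(1-m^i)$, inequality \eqref{one} gives
\[
\theta_i\le\ell^i\big(\tfrac85-\ell\big)+C\ell W_i .
\]
The maximum of $\ell^{1/2}(\frac85-\ell)$ is attained at $\ell=8/15$ and is less than $4/5$. Also $m^{-3/2}<11/5$. As $\ell\le m$ and $i\ge2$,
\[
\frac{\ell^i(\frac85-\ell)}{(\ell m)^{(i+1)/2}}=\Big(\frac\ell m\Big)^{(i-1)/2}\,\frac{\frac85-\ell}m\le\frac{\ell^{1/2}(\frac85-\ell)}{m^{3/2}}<\frac95 .
\]
In the other direction, $-\theta_i\le\ell^{i+1}\le(\ell m)^{(i+1)/2}$. Thus
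\[
|\theta_i|\le\tfrac95(\ell m)^{(i+1)/2}+C\ell W_i .
\]
The first two terms of \eqref{Q} have sum at least $2(\ell m)^{(i+1)/2}|a_i||b_i|$. Consequently
\[
Q_i\ge\tfrac1{10}\big(m\ell^i|a_i|^2+\ell m^i|b_i|^2\big)-C\ell W_iZ_i-2\ell W_i^2 .
\]
The first term on the right is comparable to $\ell Z_i^2$, so Young's inequality proves \eqref{Qlow}.

\emph{Summing over the layers.} If $|b_1|^2\ge1/2$, then $Q_1\gtrsim\ell\kappa$ by \eqref{Q1}. The other terms add up to $O(\omega^2\ell\kappa)$ by \eqref{Qup}, which gives the lower bound for small $\omega$.

If $|b_1|^2<1/2$, then $\kappa>1/2$. By \eqref{Q1}, inequality \eqref{Qlow} then holds for $i=1$ as well, after decreasing $c_0$. For $\omega^2\le1/2$ we have
\[
\sum_i\omega^{2i-2}W_i^2\le2\omega^2\sum_i\omega^{2i-2}Z_i^2 .
\]
Since $\sum_iZ_i^2\ge|b|^2=1$, for small $\omega$ we obtain
\[
\sum_i\omega^{2i-2}Q_i\ge(c_0-2C_0\omega^2)\,\ell\sum_i\omega^{2i-2}Z_i^2\ge\tfrac12c_0\,\omega^{2r-2}\ell .
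\]
As $\kappa\le4$, the proof is complete. \qed

\smallskip
From now on $\omega=\omega(\G)$ is fixed.

\section{Using curvature to prove Theorem \ref{main}}\label{measures}

For a finite Borel measure $\mu$ on $\G$, put $M\mu(x)=\sup_{t>0}\mu(B(x,t))/t$ and
\[
\MM(\mu)=\int(M\mu)^2\,d\mu,\qquad\JJ(\mu)=\iint_0^\infty\beta_\mu(x,t)^2\,\frac{\mu(B(x,t))}t\,\frac{dt}t\,d\mu(x).
\]
Theorem \ref{main} will follow from the next three estimates, which require no growth or doubling assumption.

\begin{theorem}\label{energy}
Let $\mu$ be a finite nonatomic Borel measure on $\G$, and let $K$ be an odd kernel. Then
\begin{align}
c^2(\mu)&\lesssim\sup_{\ve>0}\|T^\CC_\ve\mu\|^2_{L^2(\mu)}+\MM(\mu),\label{Ea}\\
\sup_{\ve>0}\|T^K_\ve\mu\|^2_{L^2(\mu)}&\lesssim_K c^2(\mu)+\MM(\mu),\label{Eb}\\
\JJ(\mu)\lesssim c^2(\mu)&\lesssim\JJ(\mu)+\MM(\mu).\label{Ec}
\end{align}
The constant in \eqref{Eb} depends on $K$ only through finitely many of its $C^n$ bounds.
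\end{theorem}

Until Section \ref{conclusion} we fix such a measure $\mu$. Only the first inequality in \eqref{Ec} has content when $\MM(\mu)=\infty$, so elsewhere we assume that $\MM(\mu)$ is finite.

\subsection{Preliminaries: symmetrization}

Let $F(x;y,z)$ be a Borel function, symmetric in $y$ and $z$, with
\begin{equation}\label{size}
|F(x;y,z)|\lesssim\frac1{d(x,y)\,d(x,z)} .
\end{equation}
Define
\begin{align*}
P_F(x,y,z)&=F(x;y,z)+F(y;z,x)+F(z;x,y),\\
I_\ve(F)&=\iiint_{d(x,y)>\ve,\ d(x,z)>\ve}F(x;y,z)\,d\mu^3 .
\end{align*}
Let $\Delta_\ve$ be the set of triples whose three sides all exceed $\ve$, and put $c^2_\ve(\mu)=\int_{\Delta_\ve}c^2\,d\mu^3$. This number is finite and increases to $c^2(\mu)$ as $\ve\to0$. The following computation is due to Melnikov and Verdera \cite{MV}.

\begin{lemma}\label{sym}
$\displaystyle I_\ve(F)=\frac13\int_{\Delta_\ve}P_F\,d\mu^3+O(\MM(\mu))$.
\end{lemma}

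\begin{proof}
The set $\Delta_\ve$ is symmetric, so it contributes the first term. On the rest of the domain we have $d(y,z)\le\ve$, and hence $d(x,z)\ge d(x,y)/2$. By \eqref{size}, this part is at most a constant times
\[
\int\mu(B(y,\ve))\int_{d(x,y)>\ve}\frac{d\mu(x)}{d(x,y)^2}\,d\mu(y)\le\int\ve M\mu(y)\,\frac{2M\mu(y)}\ve\,d\mu(y).\qedhere
\]
\end{proof}

For $F=\ip{\CC(x^{-1}y)}{\CC(x^{-1}z)}$ we have $I_\ve(F)=\|T_\ve^\CC\mu\|^2_{L^2(\mu)}$. Thus Lemma \ref{sym} and Theorem \ref{perm} prove \eqref{Ea}.

\subsection{Preliminaries: kernels on the line}

We now transfer identities from $\R$ to $\G$, with errors bounded by $c^2$. A \emph{direction map} is an odd, $2$-Lipschitz map $\Omega$ from $\Sp$ into the unit sphere of a Euclidean space. The identity map is an example. For an ordered triple, write $g_{ab}=\ip{\Omega(a)}{\Omega(b)}$, and define $g_{aw}$ and $g_{bw}$ in the same way. Then
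\begin{equation}\label{g}
g_{ab},\ g_{aw},\ g_{bw}=1+O(\kappa),\qquad g_{aw}-g_{ab}=O(\ell\kappa/L).
\end{equation}
These estimates follow from \eqref{dirs} and two identities for unit vectors:
\begin{align*}
g_{ab}&=1-\tfrac12|\Omega(a)-\Omega(b)|^2,\\
g_{aw}-g_{ab}&=\ip{\Omega(a)-\tfrac12\Omega(b)-\tfrac12\Omega(w)}{\Omega(w)-\Omega(b)} .
\end{align*}

A \emph{line kernel} is a real Borel function $\Psi$ on $(\R\setminus\{0\})^2$ such that $\Psi(u,v)=\Psi(v,u)=\Psi(-u,-v)$. Its symmetrization over three points of $\R$ with consecutive gaps $\ell$ and $m$ is
\[
P\Psi(\ell,m)=\Psi(\ell,\ell+m)+\Psi(m,\ell+m)+\Psi(\ell,-m).
\]
For $u,v>0$ let $\Psi_\pm(u,v)=\frac12(\Psi(u,v)\pm\Psi(u,-v))$. We lift $\Psi$ to $\G$ by
\[
\Psi^\Omega(x;y,z)=\Psi_+(u,v)+\Psi_-(u,v)\,\ip{\Omega(\widehat{x^{-1}y})}{\Omega(\widehat{x^{-1}z})},
\]
where $u=d(x,y)$ and $v=d(x,z)$. We call $\Psi$ \emph{tame} if $|\Psi(u,v)|\lesssim\max\{|u|,|v|\}^{-2}$ and
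\[
|\Psi(u,v)-\Psi(u,\tilde v)|\lesssim(\tilde v-v)/v^3\qquad\text{for }0<u\le v\le\tilde v .
\]
We will also use the products $k\otimes k$, where $k$ is an odd function on $\R\setminus\{0\}$ with
\begin{equation}\label{k}
|k^{(n)}(u)|\le|u|^{-1-n},\qquad0\le n\le3 .
\end{equation}
The lifts of both kinds of kernel satisfy \eqref{size}.

\begin{lemma}\label{lift}
Suppose that $\Psi$ is tame, or that $\Psi=k\otimes k$ with $k$ as in \eqref{k}. Then, for every direction map $\Omega$ and every ordered triple,
\[
P_{\Psi^\Omega}(x,y,z)=P\Psi(\ell,m)+O\big(c(x,y,z)^2\big).
\]
\end{lemma}

\begin{proof}
The inner products that occur at the vertices $x$, $z$ and $y$ are $g_{aw}$, $g_{bw}$ and $-g_{ab}$. If $\Psi$ is tame, then \eqref{g} gives
\[
P_{\Psi^\Omega}=\Psi(\ell,L)+\Psi(m,L)+\Psi(\ell,-m)+O(\kappa/L^2).
\]
Replacing $L$ by $\ell+m=L+O(\ell\kappa)$ costs another $O(\kappa/L^2)$. If $\Psi=k\otimes k$, then
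\[
P_{\Psi^\Omega}=k(\ell)k(L)(g_{aw}-g_{ab})+k(\ell)\big(k(L)-k(m)\big)g_{ab}+k(m)k(L)g_{bw}.
\]
The first term is $O(\kappa/L^2)$ by \eqref{g}. Since $L-m\le\ell$, the coefficients of $g_{ab}$ and $g_{bw}$ in the other two terms are $O(L^{-2})$. We may therefore replace $g_{ab}$ and $g_{bw}$ by $1$, and then $k(L)$ by $k(\ell+m)=k(L)+O(\ell\kappa/L^2)$, at a total cost of $O(\kappa/L^2)$. What remains is $P\Psi(\ell,m)$. In both cases \eqref{ck} finishes the proof.
\end{proof}

\subsection{The oscillation of the density}\label{density}

Fix a direction map $\Omega$, a point $x$ and $\ve>0$. Let $\sigma$ be the restriction of $\mu$ to $\G\setminus B(x,\ve)$, and set
\[
\Theta(t)=\frac{\sigma(B(x,t))}t,\qquad U(t)=\frac1t\int_{B(x,t)}\Omega(\widehat{x^{-1}y})\,d\sigma(y).
\]
Both functions are bounded and belong to $L^2(dt/t)$. Put
\[
h(\lambda)^2=\int_0^\infty|\Theta(\lambda t)-\Theta(t)|^2\,\frac{dt}t,\qquad S_\ve(x)^2=\sup_{1/2\le\lambda\le2}h(\lambda)^2+\int_0^\infty|U(t)|^2\,\frac{dt}t .
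\]
The triangle inequality gives $h(\lambda_1\lambda_2)\le h(\lambda_1)+h(\lambda_2)$, so
\begin{equation}\label{log}
h(\lambda)\lesssim(1+|\log\lambda|)\,S_\ve(x)\qquad\text{for all }\lambda>0 .
\end{equation}
In the plane, the relation between curvature and square functions of densities was discovered by Tolsa \cite{T4}. The direction that we need comes from a single identity.

\begin{proposition}\label{square}
$\displaystyle\int S_\ve^2\,d\mu\lesssim c_\ve^2(\mu)+\MM(\mu)$.
\end{proposition}

\begin{proof}
Consider the tame line kernel
\[
\Phi(u,v)=\begin{cases}\max\{|u|,|v|\}^{-2},&uv>0,\\-2(|u|+|v|)^{-2},&uv<0.\end{cases}
\]
It satisfies $P\Phi\equiv0$. Lemmas \ref{sym} and \ref{lift} give $I_\ve(\Phi^\Omega)\lesssim c_\ve^2(\mu)+\MM(\mu)$. It therefore suffices to show that, for each $x$,
\begin{equation}\label{psd}
S_\ve(x)^2\lesssim\iint\Phi^\Omega(x;y,z)\,d\sigma(y)\,d\sigma(z).
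\end{equation}
For $u,v>0$ we have $\Phi_\pm(u,v)=\frac12\max\{u,v\}^{-2}\mp(u+v)^{-2}$. Moreover,
\begin{gather*}
\frac1{2\max\{u,v\}^2}=\int_{\max\{u,v\}}^\infty\frac{dt}{t^3},\\
\frac1{(u+v)^2}=\int_0^\infty e^{-tu}e^{-tv}\,t\,dt=\int_u^\infty\!\!\int_v^\infty\frac{6\,dt\,ds}{(s+t)^4}.
\end{gather*}
The first formula for $(u+v)^{-2}$ shows that this kernel is positive semidefinite. Hence the term with $\Phi_-$ contributes at least $\int_0^\infty|U|^2\,dt/t$ to the right side of \eqref{psd}.

By the second formula, the term with $\Phi_+$ contributes
\[
\int_0^\infty\Theta(t)^2\,\frac{dt}t-\iint\frac{6st}{(s+t)^4}\,\Theta(s)\Theta(t)\,ds\,dt .
\]
Since $\int_0^\infty6st(s+t)^{-4}\,ds=1/t$, this equals
\[
\iint\frac{3st}{(s+t)^4}\,|\Theta(s)-\Theta(t)|^2\,ds\,dt=3\int_0^\infty\frac{\lambda\,h(\lambda)^2}{(1+\lambda)^4}\,d\lambda .
\]
Finally, averaging $h(\lambda)\le h(\lambda/\lambda_1)+h(\lambda_1)$ over $\lambda_1\in[1/2,2]$ gives $h(\lambda)^2\lesssim\int_{1/4}^4h^2$ for $\lambda\in[1/2,2]$. This proves \eqref{psd}.
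\end{proof}

\subsection{Odd kernels}

We replace $k\otimes k$ by a kernel which has the same symmetrization and whose quadratic form is bounded pointwise by $S_\ve^2$.

\begin{lemma}\label{line}
Let $k$ be odd and satisfy \eqref{k}. There are line kernels $\Psi_j$, $j\in\Z$, with the following properties.
\begin{enumerate}
\item $\Psi_j$ vanishes outside $[-5\cdot2^j,5\cdot2^j]^2$.
\item $|\Psi_j|+|v\,\partial_v\Psi_j|+|uv\,\partial_u\partial_v\Psi_j|\lesssim4^{-j}$.
\item $\int_\R\Psi_j(u,v)\,dv=0$ for all $u\ne0$.
\item $\Psi=\sum_j\Psi_j$ is tame, and $P\Psi=P(k\otimes k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $G\sim\tilde G$ if $G(y-x,z-x)$ and $\tilde G(y-x,z-x)$ have the same sum over the six permutations of any three distinct real numbers $x,y,z$. Interchanging $y$ with $z$, or $x$ with $y$, shows that
\begin{equation}\label{moves}
G(u,v)\sim G(v,u)\sim G(-u,v-u).
\end{equation}
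Two line kernels related by $\sim$ have the same symmetrization.

Use an even, smooth, dyadic partition of unity to write $k=\sum_jk_j$, with $k_j$ supported in $\{2^{j-1}\le|u|\le2^{j+1}\}$. Then
\[
k\otimes k=\sum_j(A_j\otimes k_j+k_j\otimes A_j),\qquad A_j=\tfrac12k_j+\sum_{i<j}k_i .
\]
It suffices to find $\Psi_j\sim2A_j\otimes k_j$ satisfying (1)--(3), because (1) and (2) imply that the sum is tame. By scaling we may take $j=0$. Since $A_0$ is odd, \eqref{moves} gives
\[
2A_0(u)k_0(v)\sim G(u,v):=A_0(u)\big(k_0(v)-k_0(v-u)\big).
\]
The function $G$ is even and vanishes outside $[-2,2]\times[-4,4]$, and $\int G\,dv=0$. From $|A_0(u)|\lesssim|u|^{-1}$, $|A_0'(u)|\lesssim|u|^{-2}$ and $\|k_0\|_{C^3}\lesssim1$, we get
\[
|\partial_v^nG|\lesssim1\quad(n\le2),\qquad|\partial_u\partial_v^nG|\lesssim|u|^{-1}\quad(n\le1).
\]
The function $v\mapsto\int G(u,v)\,du$ is even and has integral zero. It therefore equals $H''$ for an even function $H$ supported in $[-4,4]$ with $\|H\|_{C^4}\lesssim1$.

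Fix an even $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi=1$, and put
\[
\tilde G(u,v)=\big[G(u,v)-\varphi(u)H''(v)\big]-\varphi'(u)H'(v)-\partial_u\partial_v\big[\varphi(u)H(v-u)\big].
\]
Each of the three terms is even and has integral zero in each variable separately. The last term, with its sign, is
\[
-\varphi'(u)H'(v-u)+\varphi(u)H''(v-u)\sim\varphi'(u)H'(v)+\varphi(u)H''(v),
\]
by \eqref{moves}. Thus $\tilde G\sim G$, and $\Psi_0(u,v)=\frac12(\tilde G(u,v)+\tilde G(v,u))$ has the required properties.
\end{proof}

\begin{proof}[Proof of \eqref{Eb}]
First let $K(p)=k(\|p\|)\,\Omega(\hat p)$, where $k$ satisfies \eqref{k} and $\Omega$ is a direction map. Take $\Psi$ from Lemma \ref{line}. By Lemmas \ref{sym} and \ref{lift},
\begin{equation}\label{swap}
\|T^K_\ve\mu\|^2_{L^2(\mu)}=I_\ve\big((k\otimes k)^\Omega\big)=I_\ve(\Psi^\Omega)+O\big(c^2_\ve(\mu)+\MM(\mu)\big).
\end{equation}
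Fix $x$, and use the notation of Section \ref{density}. Let $N_\pm=uv\,\partial_u\partial_v(\Psi_j)_\pm$, so that $|N_\pm|\lesssim4^{-j}$. Write $(\Psi_j)_\pm(u,v)$ as the integral of its mixed derivative over $[u,\infty)\times[v,\infty)$. Fubini's theorem gives
\[
\iint\Psi_j^\Omega\,d\sigma\,d\sigma=\int_0^\infty\!\!\int_0^\infty\Big(N_+\Theta(u)\Theta(v)+N_-\ip{U(u)}{U(v)}\Big)\,du\,dv .
\]
Property (3) and an integration by parts show that $\int_0^\infty N_+\,dv=0$. By symmetry, $\int_0^\infty N_+\,du=0$ as well. We may therefore subtract any constant from $\Theta$ in the last display. Subtracting $\Theta(t)$, where $5\cdot2^j\le t\le10\cdot2^j$, and using the Cauchy--Schwarz inequality, we find
\[
\Big|\iint\Psi_j^\Omega\,d\sigma\,d\sigma\Big|\lesssim\int_0^1\big(|\Theta(\lambda t)-\Theta(t)|^2+|U(\lambda t)|^2\big)\,d\lambda .
\]
Integrate over these $t$ against $dt/t$ and sum over $j$. By \eqref{log},
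\[
\Big|\iint\Psi^\Omega\,d\sigma\,d\sigma\Big|\lesssim S_\ve(x)^2\int_0^1(1+|\log\lambda|)^2\,d\lambda\lesssim S_\ve(x)^2 .
\]
Proposition \ref{square} and \eqref{swap} now give \eqref{Eb} for this $K$, with a constant depending only on $\G$.

Next let $K$ be any odd kernel. Treating its components separately, we may assume that it is real. Choose an even cutoff $\chi$ which equals $1$ on $\Sp$ and is supported in $\{1/2<\|p\|<2\}\cap\{|p|<2\}$. The odd functions $\chi(p)\,tK(\delta_tp)$ are bounded uniformly in $t$, together with all their derivatives in $p$ and $\log t$. Indeed, a derivative in $\log t$ of $tK\circ\delta_t$ can be expressed through the generator of the dilations. Expand these functions in Fourier series on $[-\pi,\pi]^{N}$, where $N=\dim\G$, and evaluate on $\Sp$. This gives
\[
K(p)=\sum_{\xi\in\Z^N}k_\xi(\|p\|)f_\xi(\hat p),\qquad f_\xi(a)=\frac{\sin\ip\xi a}{2(1+|\xi|)},
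\]
where $|k_\xi^{(n)}(t)|\lesssim_K(1+|\xi|)^{-N-1}t^{-1-n}$ for $n\le3$. Extend each $k_\xi$ to an odd function. Each $f_\xi$ is odd, $\frac12$-Lipschitz and bounded by $\frac12$. It is thus the first coordinate of the direction map
\[
\Omega_\xi(a)=\Big(f_\xi(a),\ \sqrt{1-f_\xi(a)^2}\;a\Big).
\]
Apply the first part of the proof to each term, and sum by Minkowski's inequality.
\end{proof}

\subsection{The $\beta$-numbers}

\begin{proof}[Proof of \eqref{Ec}]
For fixed $x$, write $\Lambda_x(y,z)=\Lambda(\widehat{x^{-1}y},\widehat{x^{-1}z})$. By \eqref{ck} and \eqref{angles}, every triple of distinct points satisfies
\begin{equation}\label{vertex}
\frac{\Lambda_x(y,z)^2}{\max\{d(x,y),d(x,z)\}^2}\lesssim c(x,y,z)^2,
\end{equation}
and the reverse inequality holds when $x$ is the middle point of the triple.

Let $e\in V_1$ be a unit vector. For $a\in\Sp$ we have $\dist(a,\R e)\approx\Lambda(a,e)$. Dilations preserve both $\R e$ and its orthogonal complement. Hence, for $0<\|p\|\le t$,
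\begin{equation}\label{dist}
(\|p\|/t)^r\Lambda(\hat p,e)\lesssim\dist(\delta_{1/t}p,\R e)\lesssim\Lambda(\hat p,e).
\end{equation}

Given $b\in\Sp$, choose a unit vector $e\in V_1$ with $b_1=|b_1|e$. Then $\Lambda(b,e)\lesssim|b'|$, and so $\Lambda(a,e)\lesssim\Lambda(a,b)$ for all $a\in\Sp$. Use this $e$ in the definition of $\beta_\mu(x,t)$, with $b=\widehat{x^{-1}z}$, and integrate over $z\in B(x,t)$. We obtain
\[
\beta_\mu(x,t)^2\,\frac{\mu(B(x,t))}t\lesssim\frac1{t^2}\iint_{B(x,t)^2}\Lambda_x^2\,d\mu\,d\mu .
\]
Integrating against $dt/t$ and $d\mu(x)$, and using \eqref{vertex}, gives $\JJ(\mu)\lesssim c^2(\mu)$.

For the other inequality, use the notation of Section \ref{density} with $\Omega$ the identity. Put
\[
E(t)=\frac1{t^2}\iint_{B(x,t)^2}\Lambda_x^2\,d\sigma\,d\sigma,\qquad\mathcal E_\ve(x)=\int_0^\infty E(t)\,\frac{dt}t<\infty .
\]
Every triple has a middle point, so the reverse of \eqref{vertex} gives
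\begin{equation}\label{cE}
c_\ve^2(\mu)\lesssim\int\mathcal E_\ve\,d\mu .
\end{equation}
Let $0<\vt<1/4$. Split $B(x,t)$ into $X=B(x,\vt t)$ and $Y=B(x,t)\setminus X$. The set $X\times X$ contributes $\vt^2E(\vt t)$ to $E(t)$. By \eqref{dist} and the triangle inequality for $\Lambda$, the set $Y\times Y$ contributes $O(\vt^{-2r}\beta_\mu(x,t)^2\Theta(t))$. To estimate the contribution of $X\times Y$, we may assume that $\Theta(t)>0$. Set
\[
\Gamma(t)=|\Theta(\vt t)-\Theta(t)|+|\Theta(4\vt t)-\Theta(t)| .
\]
If $\Gamma(t)>\Theta(t)/4$, then this contribution is $O(\vt\,\Theta(\vt t)\Theta(t))=O(\vt\,\Gamma(t)^2)$.

Otherwise the annulus $Z=B(x,4\vt t)\setminus X\subset Y$ satisfies
\[
\sigma(Z)\ge\tfrac74\vt t\,\Theta(t)\ge\max\{\sigma(X),\vt\sigma(Y)\}.
\]
Averaging the triangle inequality for $\Lambda$ over an intermediate point in $Z$, we get
\[
\iint_{X\times Y}\Lambda_x^2\,d\sigma\,d\sigma\le\frac2\vt\iint_{X\times Z}\Lambda_x^2\,d\sigma\,d\sigma+2\iint_{Z\times Y}\Lambda_x^2\,d\sigma\,d\sigma .
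\]
The first term on the right is at most $32\vt t^2E(4\vt t)$, and $Z\times Y\subset Y\times Y$. Thus in all cases
\[
E(t)\lesssim\vt^{-2r}\beta_\mu(x,t)^2\Theta(t)+\vt E(\vt t)+\vt E(4\vt t)+\vt\,\Gamma(t)^2 .
\]
Integrate against $dt/t$. If $\vt$ is small, the two terms containing $E$ can be absorbed on the left, and \eqref{log} gives
\[
\mathcal E_\ve(x)\lesssim\vt^{-2r}\int_0^\infty\beta_\mu(x,t)^2\Theta(t)\,\frac{dt}t+\vt\,|\log\vt|^2S_\ve(x)^2 .
\]
By \eqref{cE} and Proposition \ref{square},
\[
c_\ve^2(\mu)\lesssim\vt^{-2r}\JJ(\mu)+\vt\,|\log\vt|^2\big(c_\ve^2(\mu)+\MM(\mu)\big).
\]
Fix $\vt$ so small that the finite quantity $c_\ve^2(\mu)$ can be absorbed, and let $\ve\to0$.
\end{proof}

This completes the proof of Theorem \ref{energy}.

\subsection{Proof of Theorem \ref{main}}\label{conclusion}

We use the following special case of the nonhomogeneous $Tb$ theorem. The weak boundedness hypothesis of that theorem is automatic for antisymmetric kernels.

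\begin{theorem}[Hyt\"onen and Martikainen \cite{HM}]\label{T1}
Let $\mu$ have linear growth on a doubling metric space. Let $T$ be an integral operator whose kernel is bounded, is antisymmetric, vanishes when $d(x,y)$ is large, and satisfies the standard estimates \eqref{CZ}. Suppose that for every ball $B$ there is a constant $c_B$ with
\[
\int_B|T1-c_B|^2\,d\mu\le A\mu(4B).
\]
Then the norm of $T$ on $L^2(\mu)$ is bounded in terms of $A$ and the growth and doubling constants alone.
\end{theorem}

In the rest of this section, constants may also depend on $K$ and on the constants in the condition being assumed. The implication (2)$\Rightarrow$(1) is trivial.

\smallskip
(1)$\Rightarrow$(3). Linear growth follows from a standard argument of David \cite{D2}, which we include. We have $|\CC(p)|\approx1/\|p\|$, so by \eqref{CZ} there is $\vt\in(0,1/10)$ with the following property. If $B_1$ and $B_2$ have radius $\vt t$, and the distance between their centers lies in $[t/4,2t]$, then the inner product of $\CC(y^{-1}x)$ with a fixed unit vector is $\gtrsim1/t$ on $B_1\times B_2$. For such balls, (1) implies that $\mu(B_1)\mu(B_2)\lesssim t^2$.

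Let $B$ be a ball of radius $t$ and positive measure. Cover it by boundedly many balls of radius $\vt t$ centered in $B$. Let $B^*$ be the ball of radius $t/2$ concentric with the heaviest of them. Each covering ball not contained in $B^*$ has measure $\lesssim t^2/\mu(B)$, so
\[
\mu(B^*)\ge\mu(B)-C_1t^2/\mu(B).
\]
If $\mu(B)^2>6C_1t^2$, iteration produces balls of radius $2^{-n}t$ and measure at least $\mu(B)/2$ whose centers converge. Their limit is an atom, which is a contradiction. So $\mu$ has linear growth.

Now let $E$ be a bounded Borel set. Then $\MM(\mu|_E)\lesssim\mu(E)$, and \eqref{Ea} together with (1) gives
\begin{equation}\label{subsets}
c^2(\mu|_E)\lesssim\mu(E).
\end{equation}

(3)$\Rightarrow$(4). The integral in (4) is at most $\JJ(\mu|_{2B})$. By \eqref{Ec}, this is $\lesssim c^2(\mu|_{2B})\lesssim\mu(2B)$.

\smallskip
(4)$\Rightarrow$(2). Let $B$ have radius $R$. The integrand defining $\JJ(\mu|_B)$ is at most $(\mu(B)/t)^2$, so the scales $t>R$ contribute $O(\mu(B))$. With (4), this gives $\JJ(\mu|_B)+\MM(\mu|_B)\lesssim\mu(2B)$.

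Let $K$ be an odd kernel. Take a smooth function $\psi$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For $0<\ve<s$, the functions
\[
K(p)\big(\psi(\|p\|/\ve)-\psi(\|p\|/s)\big)
\]
are odd kernels with uniform bounds. Let $T$ be the operator on $L^2(\mu)$ defined by one of them. Applying \eqref{Eb} and \eqref{Ec} to $\mu|_{2B}$, we get
\[
\int_{2B}|T\chi_{2B}|^2\,d\mu\lesssim\mu(4B).
\]
By \eqref{CZ} and linear growth, $T\chi_{\G\setminus2B}$ has oscillation $O(1)$ on $B$. Theorem \ref{T1} therefore bounds $T$ uniformly in $\ve$ and $s$. Let $s\to\infty$ and use Fatou's lemma. The resulting smooth truncation differs from $T^K_\ve$ by an operator whose kernel is $O(\ve^{-1}\chi_{\{d(x,y)\le2\ve\}})$. Schur's test bounds this difference uniformly, and (2) follows. \qed

\section{Bi-Lipschitz maps}\label{maps}

On a nearly collinear triple, $d$ is nearly additive, while any other metric $\rho$ is subadditive. Hence $d-\rho$ nearly satisfies the reverse triangle inequality, and the kernel built from it has nearly negative symmetrization. Since an $L^2$ norm cannot be negative, we obtain the following estimate. For bi-Lipschitz maps of the plane and measures of linear growth, it is the main curvature estimate of \cite{T3}.

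\begin{proposition}\label{metric}
Let $\mu$ be a finite measure concentrated on a Borel set $E\subset\G$. Let $\rho$ be any metric on $E$ with $A^{-1}d\le\rho\le Ad$, and let $c_\rho$ be its Menger curvature. Then
\[
c_\rho^2(\mu)\lesssim_Ac^2(\mu)+\MM(\mu).
\]
\end{proposition}

\begin{proof}
We may assume that the right side is finite and, after dividing $\rho$ by $2A$, that $\rho\le d/2$. Put $\tau=d-\rho$, so that $d/2\le\tau\le d$. On $E$, define
\[
k(x,y)=\frac{\widehat{x^{-1}y}}{\tau(x,y)},\qquad F(x;y,z)=\ip{k(x,y)}{k(x,z)} .
\]
Then $F$ satisfies \eqref{size}, and $I_\ve(F)\ge0$ because it is a squared $L^2$ norm.

For an ordered triple, write $\tau_1=\tau(x,y)$, $\tau_2=\tau(y,z)$ and $\tau_3=\tau(x,z)$. We have $|\tau_2-\tau_3|\le2\ell$. By \eqref{g} with $\Omega$ the identity,
\begin{align*}
\tau_1\tau_2\tau_3P_F&=\tau_2(g_{aw}-g_{ab})+(\tau_2-\tau_3)g_{ab}+\tau_1g_{bw}\\
&=\tau_1+\tau_2-\tau_3+O(\ell\kappa).
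\end{align*}
Let $e_\rho=\rho(x,y)+\rho(y,z)-\rho(x,z)\ge0$. By \eqref{ck}, the last line equals $-e_\rho+O(\ell\kappa)$. Since $\tau_1\tau_2\tau_3\approx\ell L^2$ and $\tau_1\tau_2\tau_3\le\ell L^2$,
\[
\frac{e_\rho}{\ell L^2}\le C\,c(x,y,z)^2-P_F(x,y,z).
\]
Of the three triangle excesses for $\rho$, the smallest is the one in which the $\rho$-longest side is subtracted. Thus \eqref{heron}, applied to $\rho$, gives $c_\rho^2\lesssim_Ae_\rho/(\ell L^2)$. Integrate over $\Delta_\ve$. By Lemma \ref{sym} and the inequality $I_\ve(F)\ge0$,
\[
\int_{\Delta_\ve}c_\rho^2\,d\mu^3\lesssim_A Cc_\ve^2(\mu)-\int_{\Delta_\ve}P_F\,d\mu^3\lesssim c^2(\mu)+\MM(\mu).
\]
Now let $\ve\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilip}]
The measure $\nu=f_\#\mu$ has linear growth. Let $B$ be a ball in $\G'$ and let $E=f^{-1}(B)$, which is bounded. Apply Proposition \ref{metric} to $\mu|_E$ and to the metric pulled back by $f$. With \eqref{subsets}, this gives
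\[
c^2(\nu|_B)\le C\big(c^2(\mu|_E)+\MM(\mu|_E)\big)\le C'\mu(E)=C'\nu(B),
\]
with constants independent of $B$. This is condition (3) for $\nu$.
\end{proof}

\section{Singular integrals on regular and rectifiable sets}\label{regular}

For a triple with sides $\ell\le m\le L$, write $\partial=\ell+m-L$. We will use two known results about metric spaces. The first is due to F\"assler and Violo \cite{FV}, who built on work of Hahlomaa \cite{H1} and Schul \cite{S}. We state their condition $\mathrm{GLem}(\kappa,1)$ in its integral form, which is obtained by summing over dyadic cubes.

\begin{theorem}[\cite{FV,H1,S}]\label{FV}
A $1$-regular set $E$ in a complete, doubling, quasiconvex metric space lies in a regular curve if and only if
\begin{equation}\label{FVcond}
\iiint_{(E\cap B(x,t))^3}\frac{\partial}{L^3}\,d\ha^1\,d\ha^1\,d\ha^1\le Ct\qquad(x\in E,\ t>0).
\end{equation}
\end{theorem}

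\begin{theorem}[Hahlomaa \cite{H2}]\label{Hah}
A metric space $F$ with $\ha^1(F)<\infty$ and $c^2(\ha^1|_F)<\infty$ is rectifiable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{sets}]
(1) Let $\mu=\ha^1|_E$, and allow constants to depend on $E$. By \eqref{heron}, $\partial/L^3\lesssim c^2$. If $\CC$ is bounded on $L^2(\mu)$, then condition (3) of Theorem \ref{main} gives \eqref{FVcond}, and $E$ lies in a regular curve.

Conversely, assume \eqref{FVcond}. It suffices to prove that $c^2(\mu|_B)\lesssim t$ whenever $B=B(x_0,t)$, $x_0\in E$ and $t\le\diam E$. Indeed, if a ball $B'$ of radius $R$ meets $E$, this bound and \eqref{Ec} give
\[
\JJ(\mu|_{2B'})\lesssim\min\{R,\diam E\}\lesssim\mu(2B'),
\]
which implies condition (4) of Theorem \ref{main}.

Fix $x\in E\cap B$. By regularity, we can choose $\vt<1/2$ so that the annuli
\[
A_k=B(x,2\vt^kt)\setminus B(x,2\vt^{k+1}t),\qquad k\ge0,
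\]
satisfy $\mu(A_k)\approx\vt^kt$. Let $\Lambda_{i,j}$ be the $L^2(\mu\times\mu)$ average of $\Lambda_x$ over $A_i\times A_j$, and put $\lambda_k=\Lambda_{k,k+2}+\Lambda_{k,k+3}$. The numbers $\Lambda_{i,j}$ inherit the triangle inequality. Hence $\Lambda_{k,k}\le2\lambda_k$ and $\Lambda_{k,k+1}\le\lambda_k+\lambda_{k+1}$. It follows that $\Lambda_{i,j}\le2\sum_{k=i}^j\lambda_k$ for $i\le j$. Therefore
\begin{align*}
\iint_{B\times B}\frac{\Lambda_x(y,z)^2\,d\mu(y)\,d\mu(z)}{\max\{d(x,y),d(x,z)\}^2}&\lesssim\sum_{i\le j}\vt^{j-i}\Lambda_{i,j}^2\\
&\lesssim\sum_{i\le k\le j}\vt^{j-i}(j-i+1)\lambda_k^2\lesssim\sum_k\lambda_k^2 .
\end{align*}
If $y\in A_k$ and $z\in A_{k+2}\cup A_{k+3}$, then all three sides of $\{x,y,z\}$ are comparable to $\vt^kt$. Lemma \ref{triple} then gives $\Lambda_x(y,z)^2\lesssim\kappa\lesssim\partial/L$. Thus
\[
\sum_k\lambda_k^2\lesssim\iint_{3B\times3B}\frac\partial{L^3}\,d\mu(y)\,d\mu(z).
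\]
Integrate over $x\in B$. The reverse of \eqref{vertex} at middle points, together with \eqref{FVcond}, yields $c^2(\mu|_B)\lesssim t$.

(2) If $F\subset E$ is compact and $\CC$ is bounded on $L^2(\ha^1|_F)$, then $c^2(\ha^1|_F)<\infty$ by Theorem \ref{main}. So $F$ is rectifiable by Theorem \ref{Hah}. This proves one direction.

Suppose now that $E$ is rectifiable. By Kirchheim's decomposition \cite{K}, almost all of $E$ is covered by countably many sets $F\subset E$, each a bi-Lipschitz image of a compact subset of $\R$. Lebesgue measure on such a subset has linear growth and zero curvature. By Theorem \ref{bilip}, applied to a map from the Carnot group $\R$, its image satisfies condition (3) of Theorem \ref{main}. This image is comparable to $\ha^1|_F$, so $\CC$ is bounded on $L^2(\ha^1|_F)$.
\end{proof}

\end{document}
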